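# The Minimax Error of Every Continuous Density Functional

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the minimax error of estimating $\int f(p_1,\dots,p_k)$ for every continuous integrand $f$, where the $p_i$ are $\beta$-Hölder densities on $[0,1]^d$ with values in a fixed compact subinterval of $(0,\infty)$. For each sample size $n$ and failure probability $e^{-t}$, $3\le t\le n$, the answer is the largest, over $m$, of the errors of approximating $f$ by polynomials of degree less than $m$ on cubes of an explicit side $a_m$. The upper and lower bounds agree up to constant factors in the error and in the side lengths, and these constants do not depend on $f$. As consequences, we obtain the optimal exponential concentration of entropy and divergence estimators, and we find how smooth an individual integrand must be to admit a given rate.

## 1 Introduction

Entropies, divergences and many distances between distributions are *density functionals*, that is, quantities
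$$F(p)=\int_{[0,1]^d} f(p_1(x),\dots,p_k(x))\,dx. \tag{1}$$
The integrand $f$ is known, and we observe $n$ independent points from each unknown density $p_i$. We ask how the best possible accuracy depends on $f$.

### 1.1 Motivations and Goals

Singh and Póczos [20] sought guarantees that cover a large class of integrands and hold with exponentially small failure probability. Such guarantees give valid tests and can be combined over many estimates. For twice differentiable $f$, their plug-in estimator has bias $O(n^{-\beta/(\beta+d)})$ and sub-Gaussian fluctuations. They noted that lower bounds for general functionals of several densities were missing, and that faster estimators were not known to concentrate.

**Our main contribution** is a formula for the minimax error that holds for every continuous $f$, any number of densities, every smoothness and dimension, and every failure probability between $e^{-n}$ and $e^{-3}$. Its first two terms are the parametric rate and the classical rate for smooth functionals. Its last term governs singular integrands. Between them lie about $\log n$ further terms, which produce infinitely many distinct regimes.

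### 1.2 Related Work

For sufficiently smooth integrands, the rate $n^{-1/2}+n^{-4\beta/(4\beta+d)}$ is due to [2, 3, 11, 14], with extensions to divergences in [12]. Efficient two-sample estimation is studied in [1]. Exponential concentration was obtained for slower plug-in estimators in [16, 20]. The functionals in [20] are written with one variable per density. We use the form (1) taken by divergences, and the two forms agree for $k=1$.

For nonsmooth functionals, Lepski, Nemirovski and Spokoiny [15] introduced the two methods on which we build: unbiased estimation of an approximant, and priors with matching moments. These were developed in [4, 9, 10]. For the $L_1$ norm in white noise, [15] left a logarithmic gap, which [9] closed for Besov balls with finite integrability index but not for Hölder balls. Our exponents $\gamma_m$ appear in [15], for $d=1$, as the rates for even $L_m$ norms. Entropy estimation for densities that may vanish is treated in [10].

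Formulas covering all functionals of a given type are known for linear functionals [7] and for separable functionals of independently observed parameters [18]. Explicit rates for broad classes of separable functionals appear in [5, 8]. These are the closest precedents. They do not apply to a Hölder ball, in which perturbations at many bandwidths add up inside $f$. Worst-case results over classes of differentiable functionals are presented in [17], whereas our bounds concern each integrand separately.

We also borrow the truncation of higher-order U-statistics across resolutions from [11, 19, 21], and the intersection of confidence intervals from [6]. The main new ingredients are a truncation that is sharp for all degrees up to order $\log n$, and a matching prior built from nested bumps.

### Organization

Section 2 gives the setting and the estimator, and Section 3 states the results. Sections 4 and 5 prove the upper and lower bounds. Section 6 derives the consequences, including one for conditional mutual information.

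## 2 Density Functional Estimator

### 2.1 Notation

Fix integers $d,k\ge1$ and reals $\beta,L>0$ and $0<\kappa_1<1<\kappa_2$. Positive constants $c,C$, and those implicit in $\asymp$, depend only on these parameters unless we say otherwise. Let $\mathcal X=[0,1]^d$, $\mathcal I=[\kappa_1,\kappa_2]^k$ and $\mathbf 1=(1,\dots,1)$. For $v\in\mathbb R^k$, $|v|$ is the maximum norm. For a multi-index $j\in\mathbb N^m$ (with $0\in\mathbb N$), $|j|$ is the sum of its entries. Cubes are axis-parallel.

With $\ell=\lceil\beta\rceil-1$, let $[g]_\beta$ be the largest $(\beta-\ell)$-Hölder constant of a partial derivative of order $\ell$ of a component of $g$. We work with
$$\Sigma=\Big\{p:\mathcal X\to\mathcal I\ :\ [p]_\beta\le L,\ \textstyle\int p=\mathbf 1\Big\}.$$

For $3\le t\le n$, put
$$D=2\beta+d,\qquad \gamma_m=\frac{\beta}{D-d/m},\qquad K=\max\big\{1,\lceil\log(n^{d/D}/t)\rceil\big\}.$$
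For $1\le m\le K$, put $w_m=\min\{m,K/m\}$ and
$$a_m=w_m\Big(\frac{m\,t^{1/m}}{w_m\,n}\Big)^{\gamma_m},\qquad b_m=\Big(\frac{m\,t^{1/m}}{n}\Big)^{\gamma_m}. \tag{2}$$
Thus $a_1=\sqrt{t/n}$ and $a_K=b_K$. For continuous $f:\mathcal I\to\mathbb R$, define
$$E_m(f,a)=\sup_{\substack{\text{cubes }J\subset\mathcal I\\ \text{of side}\le a}}\ \inf_{\deg P<m}\ \sup_J|f-P|,\qquad \Omega_{n,t}(f,\lambda)=\inf_{A\text{ affine}}\ \max_{1\le m\le K}E_m(f-A,\lambda a_m).$$
The infimum over $A$ affects only the term $m=1$.

### 2.2 Problem Statement

We observe independent samples of size $n$ from $p_1,\dots,p_k$. Allowing randomized estimators, we study
$$R_{n,t}(f)=\inf\Big\{r:\ \text{some }\hat F\text{ satisfies }\sup_{p\in\Sigma}\mathbb P_p\big(|\hat F-F(p)|>r\big)\le e^{-t}\Big\}.$$
Subtracting an affine function from $f$ changes $F$ by a known constant, so it does not change $R_{n,t}(f)$.

### 2.3 Estimator

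The estimator uses large constants $\lambda$ and $K_0$, chosen in this order. If $f$ is affine, there is nothing to estimate. Otherwise, subtract an affine function so that
$$\Phi:=\max_{m\le K}E_m(f,\lambda a_m)\le 2\,\Omega_{n,t}(f,\lambda).$$
Divide $\mathcal X$ into $M=h^{-d}$ cubic blocks, where $1/h=\lceil(n/K)^{1/D}\rceil$.

If $K\le K_0$, take the projection estimator of $p$ onto blockwise polynomials of degree at most $\ell$, clip its values to $\mathcal I$, and plug it into (1).

If $K>K_0$, retain an independent $\mathrm{Poisson}(n/(100k))$ number of points from each sample. If any of these numbers exceeds $n$, output $f(\mathbf 1)$. Otherwise split the retained points into two halves by fair coin tosses. Put
$$\delta=h^\beta,\qquad N=M/t,\qquad \nu=nh^d/(200k).$$
Rescale each block to $\mathcal X$, without changing the values of $p$. Let $\Pi_j$ be the orthogonal projection onto piecewise polynomials of degree at most $\ell$ on dyadic cubes of side $2^{-j}$. Let $\Delta_j=\Pi_j-\Pi_{j-1}$, with $\Pi_{-1}=0$, and write $\Delta_j(x,y)$ for its kernel. On each block, proceed as follows.

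1. From the first half, form the unbiased projection estimator $\tilde p$ of $\Pi_0p$. Let the *pilot* $q$ be its $L_2$ projection onto the convex set of $\mathcal I$-valued polynomials of degree at most $\ell$. Write $r=p-q$.

2. Let $P_u(v)$ be the polynomial approximation of $f(u+v)$ given by Lemma 4 below. Expand $\int[P_{q(x)}(r(x))-P_{q(x)}(0)]\,dx$ into terms $\int g\,r_{\iota_1}\cdots r_{\iota_m}$, where each function $g$ is known.

3. Let $\eta_i$ be the counting measure of the second half of sample $i$, and let $\hat r_i=\eta_i/\nu-q_i\,dx$. Estimate each term by
$$U=\int^{\ne}H(y_1,\dots,y_m)\,\hat r_{\iota_1}(dy_1)\cdots\hat r_{\iota_m}(dy_m),$$
where $\ne$ means that no sample point is used twice. For $m=1$, take $H=g$. For $m\ge2$, take
$$H=\sum_{j\in\mathbb N^m:\ \psi(j)\le\Lambda}\int g(x)\prod_{i=1}^m\Delta_{j_i}(x,y_i)\,dx,$$
where $\psi(j)=D|j|-d\max_i j_i$ and $2^\Lambda=N(w_mK/m)^m$.

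4. Let $S$ be the sum of these statistics, and let $\bar S$ be $S$ clipped to $[-N\Phi,N\Phi]$.

The estimate of $F(p)$ is the average over blocks of $\int f(q)+\bar S$.

## 3 Main Results

**Theorem 1.** *There is $L_0=L_0(\beta,d,k,\kappa_1,\kappa_2)$ such that, if $L\ge L_0$, then for every continuous $f:\mathcal I\to\mathbb R$ and all $3\le t\le n$,*
$$c\,\Omega_{n,t}(f,c)\ \le\ R_{n,t}(f)\ \le\ C\,\Omega_{n,t}(f,C).$$
*The constants do not depend on $f$, $n$ or $t$. A single estimator attains the upper bound for all integers $t\in[3,n]$. With $t=3$, the same bounds hold for the minimax root mean squared error.*

The condition $L\ge L_0$ lets members of $\Sigma$ reach every value in $\mathcal I$, and we assume it in the rest of this section. To state consequences, put
$$\rho_{n,t}=\sqrt{\frac tn}+\Big(\frac{\sqrt t}{n}\Big)^{\frac{4\beta}{4\beta+d}},\qquad \tau_{n,t}=\sqrt{\frac tn}+n^{-\frac{\beta}{2\beta+d}}K^{-\frac{\beta+d}{2\beta+d}},$$
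and write $\nabla_vf(u)=f(u+v)-f(u)$.

**Corollary 2.** *The following hold with constants that may depend on $f$ and $\alpha>0$.*

*(a) If $f$ is not affine, then $R_{n,t}(f)\ge c\rho_{n,t}$. If $f$ is $\alpha$-Hölder, then $R_{n,t}(f)\le C(\rho_{n,t}+\tau_{n,t}^\alpha)$.*

*(b) If $f\in C^4(\mathcal I)$ is not affine, then $R_{n,t}(f)\asymp\rho_{n,t}$. One estimator satisfies, for all $p\in\Sigma$ and $0<\varepsilon\le1$,*
$$\mathbb P\big(|\hat F-F(p)|>\varepsilon\big)\le C\exp\big(-c\min\{n\varepsilon^2,\ n^2\varepsilon^{2+d/(2\beta)}\}\big). \tag{3}$$

*(c) For total variation distance, $R_{n,t}\asymp\tau_{n,t}$.*

*(d) If $R_{n,3}(f)=O(\tau_{n,3}^\alpha)$, then $f$ has Hölder–Zygmund smoothness $\alpha$ inside $\mathcal I$. That is, for integers $s>\alpha$, $|\nabla_v^sf(u)|=O(|v|^\alpha)$ locally uniformly in the interior of $\mathcal I$.*

Part (b) covers Shannon and Tsallis entropies, the KL, squared Hellinger and $\chi^2$ divergences, and the integrals defining Rényi quantities. These can be estimated with sub-Gaussian error at scale $n^{-1/2}$ exactly when $\beta\ge d/4$. The guarantee of [20] requires $\beta\ge d$.

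Parts (a) and (d) locate the threshold for the rate $n^{-1/2}$ for each non-affine integrand. It suffices that $\beta\ge d/4$ and that $f$ has smoothness $1+d/(2\beta)$. It is necessary that $\beta\ge d/4$ and that $f$ has every smaller order of smoothness inside $\mathcal I$.

The upper bound in Theorem 1 also holds for every $L>0$ and for $\kappa_1=0$, but the lower bound uses $\kappa_1>0$. The estimator uses the parameters of $\Sigma$, and we do not track how the constants depend on $d$.

## 4 Upper Bound

We prove that the estimator of Section 2.3 satisfies, for all $p\in\Sigma$,
$$\mathbb P\big(|\hat F-F(p)|>C\Phi\big)\le e^{-t}/2,\qquad \mathbb E\big(\hat F-F(p)\big)^2\le C\Phi^2. \tag{4}$$

### 4.1 Scales and Polynomials

**Lemma 3.** *If $K\ge2$, then*
$$b_m\asymp(m/n)^{\beta/D}e^{-\beta K/(mD-d)},\qquad a_m\asymp w_m^{1-\beta/D}b_m.$$
*For $m\le l\le K$,*
$$\frac{b_l}{b_m}\ge c\exp\Big(\frac{\beta K}{D}\Big(\frac1m-\frac1l\Big)\Big),\qquad \min\Big\{\frac{a_l}{a_m},\frac{b_l}{b_m}\Big\}\ge c\Big(\frac lm\Big)^3.$$

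*Proof.* Substitute $t\asymp n^{d/D}e^{-K}$ in (2), and use $0\le\gamma_m-\beta/D\le C/m$ and $1\le w_m\le m$. This gives the first line. The first ratio bound follows from $\frac1{mD-d}-\frac1{lD-d}\ge\frac1D(\frac1m-\frac1l)$. The second follows from $K(\frac1m-\frac1l)\ge\frac lm-1$ and $w_l/w_m\ge m/l$. ∎

Since $n\ge e^{K-1}$, all the $a_m$ are uniformly small when $K$ is large.

For a polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients. V. A. Markov's inequality [22] implies that a univariate polynomial of degree at most $l$, bounded by $1$ on an interval of length $b$, satisfies $|P^{(j)}|/j!\le(4l^2/b)^j/(2j)!$ there. Apply this in each variable and sum by the multinomial theorem. If $\deg P\le l$ and $|P|\le1$ on a cube of side $b$ containing $0$, then its homogeneous part $P_m$ of degree $m$ satisfies
$$\|P_m\|\le\big(Cl^2/(m^2b)\big)^m. \tag{5}$$

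**Lemma 4.** *Let $(s_m)$ be either $(a_m)$ or $(b_m)$, and let $\lambda,\Phi>0$. Suppose that $\lambda s_m\le\kappa_2-\kappa_1$ and $E_m(f,\lambda s_m)\le\Phi$ for all $m\le K$. Then for each $u\in\mathcal I$ there is a polynomial $P_u$ of degree less than $K$ such that*
$$|f(u+v)-P_u(v)|\le\Phi\quad\text{if }u+v\in\mathcal I\text{ and }|v|\le\lambda s_K/2.$$
*Its homogeneous parts satisfy $\|P_{u,m}\|\le\Phi\,(C/(\lambda s_m))^m$ for $m\ge1$, with $C$ independent of $\lambda$.*

*Proof.* Let $J_l\subset\mathcal I$ be the cube of side $\lambda s_l$ whose center is nearest to $u$ in each coordinate. These cubes contain $u$ and are nested according to size. Let $P^{(l)}$ be a best approximant of $f(u+\cdot)$ on $J_l-u$ of degree less than $l$, selected measurably in $u$. Then $P_u=P^{(K)}$ has the approximation property.

For $m<K$, telescope along $l_i=\min\{2^im,K\}$. The polynomial $P^{(m)}$ has no part of degree $m$. If $l_i<K$, then $P^{(l_{i+1})}-P^{(l_i)}$ has degree less than $2^{i+1}m$. By Lemma 3, it is bounded by $2\Phi$ on a cube containing $0$ of side at least $c\lambda8^is_m$. Hence (5) gives
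$$\|P_{u,m}\|\le2\Phi\sum_{i\ge0}\big(C2^{-i}/(\lambda s_m)\big)^m.\qquad∎$$

### 4.2 Proof of Bias and Variance Bounds

Let $K>K_0$. Constants in this subsection do not depend on $\lambda$ or on $K_0$, provided $K_0$ is large. We analyze the estimator as if unlimited observations were available. This changes it only on the overflow event, which has probability at most $k(e/(100k))^n\le e^{-n}/10$. Each half then gives, on each block, independent Poisson processes of intensities $\nu p_i$. The definitions give
$$\delta\asymp a_K,\qquad \nu\delta^2\asymp K,\qquad N\asymp e^KK^{-d/D},\qquad Na_1^2\asymp1/\nu. \tag{6}$$

**The pilot.** Taylor's theorem and the uniform boundedness of $\Pi_j$ on $L_\infty$ give $\|p-\Pi_jp\|_\infty\le C\delta2^{-\beta j}$. Shrinking $\Pi_0p$ towards $\mathbf 1$ by a factor $1-C\delta$ produces an $\mathcal I$-valued polynomial within $C\delta$ of $p$. All norms on polynomials of degree at most $\ell$ are equivalent, so
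$$\zeta:=\|p-q\|_\infty/\delta\le C+C\|\tilde p-\Pi_0p\|_2/\delta.$$
Bernstein's inequality for the coefficients of $\tilde p$ gives $\mathbb P(\zeta>y)\le Ce^{-cKy}$ for $y\ge C$. Since $N\le Ce^K$, there is a constant $\zeta_0\ge1$ with
$$\mathbb E[e^\zeta;\ \zeta>\zeta_0]\le1/N. \tag{7}$$

**Lemma 5.** *Condition on a pilot with $\zeta\le\zeta_0$. If $\|g\|_\infty\le1$ and $m\le K$, the statistic $U$ of step 3 satisfies*
$$\Big|\mathbb EU-\int g\,r_{\iota_1}\cdots r_{\iota_m}\Big|\le(Ca_m)^m,\qquad \operatorname{Var}U\le N(Ca_m)^{2m}.$$

*Proof.* For $m=1$, $U$ is unbiased with variance at most $C/\nu$, and (6) applies. Let $m\ge2$. Since $1\le w_mK/m\le(K/m)^2$, we have $\Lambda\asymp K$. Since $\Delta_jq=0$ for $j\ge1$, we have $\|\Delta_jr\|_\infty\le C\delta2^{-\beta j}$ for all $j\geq 0$.

*Counting.* For $j\in\mathbb N^l$, let $\operatorname{ex}(j)=\max_i j_i-|j|/l$. Then
$$\beta|j|=\gamma_l\big(\psi(j)+d\operatorname{ex}(j)\big),\qquad d\big(|j|-\max_i j_i\big)=\psi(j)-2\beta|j|. \tag{8}$$
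We claim that, for $y\ge0$,
$$\sum_{j\in\mathbb N^l:\ y\le\psi(j)<y+1}2^{-(\beta d/D)\operatorname{ex}(j)}\le C^l\min\{l,\,1+y/l\}^l. \tag{9}$$
Since $\psi(j)\ge2\beta|j|$, the sum has at most $C^l(1+y/l)^l$ terms. For the other bound, let $z_i=\max_{i'}j_{i'}-j_i$, so that $\operatorname{ex}(j)=|z|/l$ and $\psi(j)=(Dl-d)\max_i j_i-D|z|$. Each $z$ arises from at most $C$ terms. The sum is therefore at most $C(1-2^{-\beta d/(Dl)})^{-l}\le(Cl)^l$.

*Bias.* We have $\mathbb EU=\sum_{\psi(j)\le\Lambda}\int g\prod_i\Delta_{j_i}r_{\iota_i}$. Put $B=(\delta w_m)^m2^{-\gamma_m\Lambda}$. By (8) and (9), the bias is at most
$$(C\delta)^m\sum_{\psi(j)>\Lambda}2^{-\beta|j|}\le C^mB\sum_{i\ge0}2^{-\beta i/D}(1+i/m)^m\le C^mB.$$
The last step uses $1+x\le C2^{\beta x/(2D)}$. Since $h^D\le K/n$,
$$B^{1/m}=w_m\Big(\frac{m\,t^{1/m}h^D}{w_mK}\Big)^{\gamma_m}\le a_m.$$

*Variance.* Regard the $\eta_i$ as one process on $\mathcal X\times\{1,\dots,k\}$, symmetrize $H$, and write $\hat r=r+(\eta/\nu-p)$. The isometry for multiple Poisson integrals [13, Ch. 12] gives
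$$\operatorname{Var}U=\sum_{l=1}^m\binom ml^2\,l!\,\nu^{-l}\int H_l^2\,p^{\otimes l}.$$
Here $H_l$ is an average of functions obtained from $H$ by integrating $m-l$ variables against $r$ and permuting the rest. Appending an entry to $j$ cannot decrease $\psi(j)$. So each of these functions has the form
$$\sum_{j\in\mathbb N^l:\ \psi(j)\le\Lambda}\int g_j(x)\prod_{i=1}^l\Delta_{j_i}(x,y_i)\,dx,\qquad \|g_j\|_\infty\le(C\delta)^{m-l}.$$

The summands are orthogonal for Lebesgue measure. If $j_1$ is a largest entry, the summand is the projection $\Delta_{j_1}$, acting in $y_1$, of $g_j(y_1)\prod_{i\ge2}\Delta_{j_i}(y_1,y_i)$. Since $\int\Delta_j(x,y)^2dy\le C2^{dj}$, its squared norm is at most $C^l\|g_j\|_\infty^2\,2^{d(|j|-\max_i j_i)}$.

Now $1-2\gamma_l\le1-\gamma_l-\gamma_m$, and the right side is at least $\frac12-\gamma_2>0$. Summing a geometric series with (8) and (9) gives
$$\int H_l^2\,p^{\otimes l}\le C^m\delta^{2(m-l)}w_l^{\,l}\,2^{(1-\gamma_l-\gamma_m)\Lambda}.$$
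Let $\vartheta=mw_m/K=\min\{m^2/K,1\}$. By (6), $l!\,\nu^{-l}w_l^{\,l}\le(C\delta^2\vartheta)^l$. Also $\gamma_l-\gamma_m\ge c(m-l)/m^2$, so
$$2^{-(\gamma_l-\gamma_m)\Lambda}\le e^{-c(m-l)K/m^2}\le(C\vartheta)^{m-l}.$$
Therefore $\operatorname{Var}U\le(C\delta^2\vartheta)^m2^{(1-2\gamma_m)\Lambda}=C^mNB^2$. ∎

### 4.3 Proof of Upper Bound

Take $\lambda\ge1$. Chaining the bound $E_1(f,a_1)\le\Phi$ gives
$$|f(u)-f(u')|\le2\Phi\,(1+|u-u'|/a_1). \tag{10}$$

If $K\le K_0$, the projection estimator has expected $L_1$ error at most $Cn^{-\beta/D}\le Ca_1$. Changing one observation changes this error by at most $C/n$. By McDiarmid's inequality, it exceeds $Ca_1+C\sqrt{y/n}$ with probability at most $e^{-y}$. Clipping does not increase it, so (10) gives (4).

Let $K>K_0$. On a block, put $T=\int[f(p)-f(q)]$, so that the block's error is $Z=\bar S-T$. Choose $\lambda$ so large that $\zeta_0\delta\le\lambda a_K/2$ and the series below is at most $1$. Then choose $K_0$ large enough for Lemma 4 to apply. There are at most $k^m$ monomials of degree $m$. On $\{\zeta\le\zeta_0\}$, Lemmas 4 and 5 and Minkowski's inequality give
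$$|\mathbb E[S\mid q]-T|\le2\Phi+\Phi\sum_{m\ge1}(C/\lambda)^m\le3\Phi,\qquad \operatorname{Var}(S\mid q)\le N\Phi^2.$$

By (6) and (10), $|T|\le C\Phi\sqrt{KN}(1+\zeta)$ always. For large $K_0$, this is at most $N\Phi/2$ when $\zeta\le\zeta_0$. On that event,
$$|Z|\le\min\{|S-T|,\,2N\Phi\},\qquad |\bar S-S|\le2(S-T)^2/(N\Phi).$$
On its complement, $|Z|\le CN\Phi\zeta$. Together with (7), these bounds give
$$|\mathbb EZ|\le C\Phi,\qquad \mathbb E|Z|^j\le j!\,CN\Phi^2(CN\Phi)^{j-2}\quad(j\ge2).$$

The $M=Nt$ blocks are independent. By Bernstein's inequality, their average error is at most $C\Phi$ except with probability $2e^{-2t}$. Its second moment is at most $C\Phi^2$. On the overflow event, the error is at most $C\Phi\sqrt n$ by (10). This proves (4).

Finally, (4) gives a confidence interval of half-width $C\,\Omega_{n,t}(f,\lambda)$ for each integer $t\in[3,n]$. Find the least $t^*$ for which the intervals with $t\ge t^*$ have a common point, and output such a point. With probability at least $1-\sum_{t'\ge t}e^{-t'}/2\ge1-e^{-t}$, all intervals with $t'\ge t$ contain $F(p)$. The output and $F(p)$ then both lie in interval $t$. ∎

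## 5 Lower Bound

Fix $R>R_{n,t}(f)$. We prove that, after subtracting an affine function from $f$,
$$E_m(f,ca_m)\le CR\qquad(1\le m\le K). \tag{11}$$
This gives the lower bound in Theorem 1. The lower bound for root mean squared error follows by Markov's inequality. In this section $h$, $M$, $\nu$ and $K_0$ are chosen afresh.

### 5.1 Setup and the First Term

Fix a smooth $\phi:\mathcal X\to[0,1]$, supported in the interior of $\mathcal X$ and equal to $1$ on a concentric cube of volume $9/10$. Fix smooth $\xi_1,\xi_2,\xi_3:\mathcal X\to[0,1]$ with disjoint supports, such that $\int\xi_3\ge1/2$ and $\xi_1,\xi_2$ equal $1$ on congruent cubes $W,W'$ respectively. For $u,u'\in\mathcal I$, consider
$$p=\mathbf 1+(u-\mathbf 1)\xi_1+(u'-\mathbf 1)\xi_2+G-z\xi_3. \tag{12}$$
Here $G$ is smooth and supported in $W\cup W'$, has $[G]_\beta\le2$, and keeps $p$ in $\mathcal I$ on $W\cup W'$. The vector $z$ is determined by $\int p=\mathbf 1$. Choose the supports of $\xi_1,\xi_2$ so small that always $|z|\le z_0:=\min\{1-\kappa_1,\kappa_2-1\}$. Then $p\in\Sigma$ for all $L\ge L_0$, for a suitable $L_0$.

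Choose $C_0$ so that $k\,\mathbb P(\mathrm{Poisson}(C_0n)<n)\le e^{-n}/4$ for all $n$. From Poisson processes of intensity $C_0np$, we can then estimate $F(p)$ within $R$ with failure probability at most $\frac54e^{-t}$.

Fix $\varepsilon_0>0$ with $e^{\varepsilon_0t}-1\le e^{t/3}/400$ for all $t\ge3$. Call a law $\mathbb P'$ *close* to $\mathbb P$ if $1+\chi^2(\mathbb P'\|\mathbb P)\le e^{\varepsilon_0t}$. By Cauchy–Schwarz, $\mathbb P'(\mathcal E)\le\mathbb P(\mathcal E)+\sqrt{\mathbb P(\mathcal E)\chi^2}$. Hence closeness implies
$$\mathbb P(\mathcal E)\le\tfrac54e^{-t}\ \Rightarrow\ \mathbb P'(\mathcal E)\le0.23\,e^{-t/3},\qquad \mathbb P(\mathcal E)\le\tfrac14e^{-t/3}\ \Rightarrow\ \mathbb P'(\mathcal E)\le\tfrac18. \tag{13}$$
For intensities $C_0np'$ and $C_0np$, we have $1+\chi^2=\exp\big(C_0n\sum_i\int(p_i'-p_i)^2/p_i\big)$. So these laws are close if $\|p'-p\|_\infty\le\sigma$, where $\sigma=ca_1$ and $c$ is small.

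Let $\omega$ be the supremum of $|\nabla_vf(u)-\nabla_vf(u')|$ over $|v|\le\sigma$ with $u,u',u+v,u'+v\in\mathcal I$. Compare two instances of (12), in which $G$ is a rescaled copy of $v\phi$ placed on $W$ or on $W'$. They have the same $z$ and their laws are close. By (13), some estimate is within $R$ of both values of $F$. Therefore
$$\Big|\int_{\mathcal X}\big[\nabla_{v\phi(x)}f(u)-\nabla_{v\phi(x)}f(u')\big]dx\Big|\le CR.$$
Separating the set $\{\phi=1\}$ and taking suprema gives $0.9\,\omega-0.1\,\omega\le CR$.

Let $f_i(s)=\nabla_{se_i}f(\kappa_1\mathbf 1)$, where $e_i$ is a coordinate vector. Subtract a linear function from $f$ so that $f_i(\sigma)=0$ for every $i$. For $s,s'\in[0,\sigma]$ we have $|f_i(s+s')-f_i(s)-f_i(s')|\le\omega$. Thus
$$2|f_i(s)|\le|f_i(2s)|+\omega\le\max_{[0,\sigma]}|f_i|+2\omega,$$
so $\max_{[0,\sigma]}|f_i|\le2\omega$. Every coordinate step of length at most $\sigma$ therefore changes $f$ by at most $3\omega$, and
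$$|f(u)-f(u')|\le CR\,(1+|u-u'|/a_1). \tag{14}$$
If $K\le K_0$, then $a_m\le Ca_1$ for all $m$, and (11) follows. From now on $K>K_0$, with $K_0$ large.

### 5.2 Comparison of Priors

We first remove the constraint that densities have total mass one.

**Lemma 6.** *There is a constant $C_1$ with the following property. Let $u\in\mathcal I$ be known, and let $G$ be an unknown function as in (12), supported in $W$. From Poisson processes on $W$ of intensity $C_1n(u+G)$, one can estimate $\int_Wf(u+G)$ within $CR$, with failure probability at most $\frac14e^{-t/3}$.*

*Proof.* Take $u'=\mathbf 1$ in (12). Thin the data into two independent parts, one of intensity $C_0n(u+G)$. Use the counts of the other part to estimate $\int G$, and hence $z$. For large $C_1$, Bernstein's inequality gives $\hat z\in[-z_0,z_0]^k$ with $|\hat z-z|\le\sigma$, except with probability $e^{-t}/8$.

Simulate data outside $W$ from (12), with $\hat z$ in place of $z$. Given an accurate $\hat z$, the completed data have a law close to that of intensity $C_0np$. Estimate $F(p)$ from them, and subtract the integral of $f$ outside $W$ computed with $\hat z$. By (14), this adds an error of at most $CR$. The probability bound follows from (13). ∎

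Call $g:\mathcal X\to\mathbb R^k$ *admissible for $(u,h)$* if it is smooth and supported in the interior of $\mathcal X$, $u+g$ takes values in $\mathcal I$, and $\|g\|_\infty,[g]_\beta\le h^\beta$.

**Lemma 7.** *There is a constant $C_2$ with the following property. Suppose $nh^D\le K$. Let $\pi=\pi_0-\pi_1$, where $\pi_0,\pi_1$ are finitely supported probability measures on admissible functions with $\|g\|_\infty\le B$. If*
$$e^{C_2nh^dB^2}\iint e^{C_2nh^d\langle g,g'\rangle}\,d\pi(g)\,d\pi(g')\le\varepsilon_0th^d, \tag{15}$$
*then $\big|\iint f(u+g(x))\,dx\,d\pi(g)\big|\le CR$.*

*Proof.* Let $\nu=C_1nh^d$, and let $Q_i$ be the $\pi_i$-mixture of Poisson laws on $\mathcal X$ with intensity $\nu(u+g)$.

*The divergence.* Put $\bar p=\exp\int\log(u+g)\,d\pi_1$, coordinatewise, and $g_0=u-\bar p$, so $\|g_0\|_\infty\le B$. Let $\mathcal L_g$ be the likelihood ratio of intensity $\nu(u+g)$ against $\nu\bar p$. By Jensen's inequality,
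$$\int\mathcal L_g\,d\pi_1\ge\exp\Big(-\nu\sum_i\iint(u_i+g_i-\bar p_i)\,dx\,d\pi_1\Big)\ge e^{-C\nu B^2},$$
since the arithmetic and geometric means differ by at most $CB^2$. Under intensity $\nu\bar p$, the mean of $\mathcal L_g\mathcal L_{g'}$ is $\exp(\nu\langle g+g_0,g'+g_0\rangle_{L_2(1/\bar p)})$. Expanding the exponential gives
$$\chi^2(Q_0\|Q_1)\le e^{C\nu B^2}\sum_{l\ge0}\frac{(\nu/\kappa_1)^l}{l!}\Big\|\int(g+g_0)^{\otimes l}d\pi\Big\|_2^2.$$
The squared norm is at most $2^l\sum_j\binom lj\|g_0\|_2^{2(l-j)}\|\int g^{\otimes j}d\pi\|_2^2$. Resumming shows that $\chi^2(Q_0\|Q_1)$ is at most the left side of (15), for a suitable $C_2$.

*The coupling.* Place $M\asymp h^{-d}$ disjoint cubes of side $h$ in $W$. Independently on each cube, draw data from $Q_0$. Given these data, draw $g$ from the posterior under $\pi_0$ and $g'$ from the posterior under $\pi_1$. After rescaling, each of the two families assembles into a function $G$ allowed in Lemma 6.

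The data and the $g$'s have the joint law of the $\pi_0$-model. The joint law of the data and the $g'$'s has density $\prod dQ_0/dQ_1$ with respect to the $\pi_1$-model, so it is close to that model by (15). Let $Z_1,\dots,Z_M$ be the values of $\int[f(u+g)-f(u+g')]$ on the cubes. Lemma 6 and (13) give
$$\mathbb P\Big(\Big|M^{-1}\sum_iZ_i\Big|\le CR\Big)\ge\tfrac34. \tag{16}$$

The $Z_i$ are i.i.d., and (14) bounds them by $b=CR(1+h^\beta/a_1)$. Since $h^{\beta+d}/a_1\le\sqrt{Kh^d}\le C$, we have $b\le CRM$. Each of the events
$$\sum_i(Z_i-\mathbb EZ_i)\ge-Cb,\qquad \sum_i(Z_i-\mathbb EZ_i)\le Cb$$
has probability at least $1/3$. This follows from the Berry–Esseen theorem if the standard deviation of the sum exceeds a large multiple of $b$, and from Chebyshev's inequality otherwise. Each event therefore meets the event in (16), and so $|\mathbb EZ_1|\le CR$. ∎

To check (15), we will use
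$$\sum_{l\ge m}x^l/l!\le e^x(ex/m)^m\qquad(x\ge0). \tag{17}$$

### 5.3 One Bandwidth

Let $m\le K$ and $h=b_m^{1/\beta}$. By (2) and Lemma 3,
$$nh^D=m(th^d)^{1/m},\qquad th^d\le Ce^{-K}K^{d/D}\le e^{-K/2}. \tag{18}$$
Let $J\subset\mathcal I$ be a cube of side at most $\varepsilon b_m$, and let $u\in J$. Let $E$ be the uniform distance on $J$ from $f$ to the polynomials of degree less than $m$. By the Hahn–Banach and Carathéodory theorems, there is a difference $\pi$ of two finitely supported probability measures on $J-u$ that annihilates these polynomials and has $\int f(u+v)\,d\pi(v)=2E$.

Take $g=v\phi$, which is admissible for small $\varepsilon$. By (17) and (18), the left side of (15) is at most $4e^{C\varepsilon^2m}(C\varepsilon^2)^mth^d$. So Lemma 7 applies when $\varepsilon$ is a small constant. For every $x$, $\int f(u+v\phi(x))\,d\pi(v)$ has absolute value at most $2E$, and it equals $2E$ where $\phi(x)=1$. Thus $1.6E\le CR$, and
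$$E_m(f,cb_m)\le CR\qquad(1\le m\le K).$$
Lemma 4 now gives polynomials $P_u$ with
$$|f(u+v)-P_u(v)|\le CR\ \ (|v|\le cb_K,\ u+v\in\mathcal I),\qquad \|P_{u,l}\|\le R\,(C/b_l)^l\ \ (l\ge1). \tag{19}$$

### 5.4 Nested Bandwidths and Proof of Lower Bound

It remains to pass from $b_m$ to the larger scale $a_m$. We do this by spreading the $m$ orders of cancellation over about $w_m$ bandwidths.

**Lemma 8.** *Suppose $|v|=1$ and $u+sv\in\mathcal I$ for $0\le s\le(\kappa_2-\kappa_1)/2$. Then $|P_{u,m}(v)|\le R\,(C/a_m)^m$ for $1\le m<K$.*

*Proof.* Let $w=\lfloor w_m/(2D)\rfloor$. If $w\le1$, then $a_m\le Cb_m$ and (19) suffices. Otherwise $w\asymp w_m$, $w\le m$ and $2m\le K$. Write $m=\mu_0+\dots+\mu_{w-1}$ with integers $\mu_j\in[m/(2w),2m/w]$. Put
$$\bar h=(a_m/w_m)^{1/\beta},\qquad h=2^{\sum_jj\mu_j/m}\,\bar h.$$
Then $n\bar h^D=(m/w_m)(t\bar h^d)^{1/m}$, $\bar h^\beta\le b_m$, and $1\le h/\bar h\le e^{K/(2Dm)}$. By (18) and Lemma 3,
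$$nh^D\le m,\qquad h^\beta\le Cb_l\quad(2m\le l\le K). \tag{20}$$

*The perturbations.* Let $\phi_j$ be $\phi$ contracted by the factor $2^{-j}$ about the center of $\mathcal X$. Then $\phi_j=1$ on the support of $\phi_{j+1}$. For a new small constant $\varepsilon$ and $\theta\in[0,1]^w$, set
$$g_\theta=\varepsilon h^\beta v\sum_{j<w}2^{-j\beta}\theta_j\phi_j.$$
We have $\|g_\theta\|_\infty+[g_\theta]_\beta\le C\varepsilon h^\beta$, uniformly in $w$. For integer $\beta$, this holds because the derivatives of order $\beta$ of the summands have disjoint supports. For other $\beta$, it follows from
$$\sum_j\min\{2^{-j(\beta-\ell)},\ 2^{j(\ell+1-\beta)}y\}\le Cy^{\beta-\ell}\qquad(y>0).$$
So $g_\theta$ is admissible.

*The priors.* For $0<s\le1$, let $\varsigma_j$ be the signed measure with mass $2^{-\mu_j}(-1)^{\mu_j-i}\binom{\mu_j}{i}$ at $si/\mu_j$, for $0\le i\le\mu_j$. It has total variation $1$ and annihilates polynomials of degree less than $\mu_j$. Its moment of order $\mu_j$ is $\mu_j!\,(s/(2\mu_j))^{\mu_j}$. Let $\pi_s=2\bigotimes_j\varsigma_j$, which is a difference of two probability measures on $\theta$.

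Write $\langle g_\theta,g_{\theta'}\rangle=\theta^\top\Gamma\theta'$. Since $0\le\langle\phi_i,\phi_j\rangle\le2^{-d(i+j)/2}2^{-d|i-j|/2}$, Schur's test gives
$$0\preceq\Gamma\preceq C\varepsilon^2h^{2\beta}\operatorname{diag}(2^{-jD}).$$
Replacing $\Gamma$ by this diagonal matrix can only increase the double integral in (15), because its $l$-th series term is a quadratic form with matrix $\Gamma^{\otimes l}$. The integral then factors over $j$. By (17) and (20), the left side of (15) is at most
$$4e^{C\varepsilon^2m}\prod_j\Big(\frac{C\varepsilon^2nh^D2^{-jD}}{\mu_j}\Big)^{\mu_j}\le4e^{C\varepsilon^2m}\Big(\frac{C\varepsilon^2n\bar h^Dw_m}{m}\Big)^m=4e^{C\varepsilon^2m}(C\varepsilon^2)^m\,t\bar h^d.$$
As $\bar h\le h$, Lemma 7 applies for small $\varepsilon$, uniformly in $s$.

*The coefficient.* By (19) and (20), for small $\varepsilon$,
$$\Big|f(u+g_\theta)-\sum_{l<2m}P_{u,l}(g_\theta)\Big|\le CR+R\sum_{l\ge2m}(C\varepsilon)^l\le CR.$$
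Hence
$$\Psi(s)=\sum_{l<2m}\iint P_{u,l}(g_\theta(x))\,dx\,d\pi_s(\theta)$$
is bounded by $CR$ on $(0,1]$. Its $l$-th term has the form $\Psi_ls^l$, so (5) gives $|\Psi_m|\le C^mR$.

Among monomials of degree $m$ in $\theta$, only $\prod_j\theta_j^{\mu_j}$ survives integration against $\pi_s$. Therefore
$$\Psi_m=2P_{u,m}(v)\,(\varepsilon\bar h^\beta)^m\,m!\prod_j(2\mu_j)^{-\mu_j}\int\prod_j\phi_j^{\mu_j}.$$
The last integral is at least $0.9\cdot2^{-wd}\ge c^m$. Also $m!\prod_j(2\mu_j)^{-\mu_j}\ge(w/(4e))^m$. Since $w\bar h^\beta\asymp a_m$, we get $|\Psi_m|\ge|P_{u,m}(v)|(ca_m)^m$. ∎

To prove (11), let $J\subset\mathcal I$ be a cube of side at most $c'a_m$. Choose a corner $u$ of $J$ by taking, in each coordinate, the endpoint farther from $(\kappa_1+\kappa_2)/2$. Every direction from $u$ into $J$ satisfies the hypothesis of Lemma 8. By Lemma 3, $a_m\le Ca_l$ for $l\ge m$, and in particular $a_m\le Cb_K$. So for small $c'$ and $u+v\in J$, (19) and Lemma 8 give
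$$\Big|f(u+v)-\sum_{l<m}P_{u,l}(v)\Big|\le CR+R\sum_{l\ge m}(Cc')^l\le CR.$$
This proves (11) and completes the proof of Theorem 1. ∎

## 6 Applications

### 6.1 Proof of Corollary 2

By (2) and Lemma 3, $\tau_{n,t}\asymp a_K/K$ and $a_m/m\le C\tau_{n,t}$. Also $\rho_{n,t}\asymp a_1+a_2^2$ if $K\ge2$, and $\rho_{n,t}\asymp a_1$ if $K=1$.

(a) Suppose $f$ is not affine. Chaining as in (10) gives $\inf_AE_1(f-A,ca_1)\ge c'a_1$. Some second difference $\nabla_v^2f(u)$ is nonzero. For every $j$ it is a sum of $j^2$ second differences with step $v/j$, each at most $4E_2(f,2|v|/j)$ in absolute value. Hence $E_2(f,ca_2)\ge c'a_2^2$ when $K\geq2$. This gives the lower bound.

If $f$ is $\alpha$-Hölder, Taylor's and Jackson's theorems [22] give $E_m(f,Ca_m)\le C'(a_m/m)^{\min\{m,\alpha\}}$. The terms with $m\ge\alpha$ are $O(\tau_{n,t}^\alpha)$. For $3\le m<\alpha$, Lemma 3 gives
$$a_m^m/a_2^2\asymp n^{-(m-2)\beta/D}e^{(\gamma_2-\gamma_m)K}\le C,$$
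because $\gamma_2-\gamma_m\le\beta/D$ and $e^K\le en$. This gives the upper bound.

(b) We have $\tau_{n,t}^4\le C\rho_{n,t}$, so (a) gives the rate. For (3), use the single estimator of Theorem 1, and take $t$ to be the integer part of $c\min\{n\varepsilon^2,n^2\varepsilon^{2+d/(2\beta)}\}$. If $t<3$, then (3) is trivial for large $C$.

(c) Here $f=|u_1-u_2|/2$. Since $\rho_{n,t}\le C\tau_{n,t}$, part (a) gives the upper bound, and also the lower bound when $K=1$. By Bernstein's theorem [22], polynomials of degree less than $K$ cannot approximate $|x|$ on $[-1,1]$ better than $c/K$. Restricting $f$ to a segment that crosses the diagonal gives $E_K(f,ca_K)\ge c'a_K/K$.

(d) Let $u$ range over a compact subset of the interior of $\mathcal I$. For $n=2^i$ with $i\ge i_0$ large, write $\tau_i=\tau_{n,3}$, so that $\tau_{i+1}/\tau_i\to2^{-\beta/D}$. Theorem 1 gives polynomials $P_i$ of degree $O(i)$ within $C\tau_i^\alpha$ of $f$ on cubes centered at $u$ of side $\asymp i\tau_i$.

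By Bernstein's inequality for polynomials [22], the derivatives of order $s$ of $P_{i+1}-P_i$ are $O(\tau_i^{\alpha-s})$ on the middle half of the smaller cube. Summing from $i_0$, those of $P_i$ are $O(\tau_i^{\alpha-s})$ within distance $s\tau_i$ of $u$. Choosing $i$ with $\tau_{i+1}<|v|\le\tau_i$ gives
$$|\nabla_v^sf(u)|\le C\tau_i^\alpha+C|v|^s\tau_i^{\alpha-s}\le C|v|^\alpha.\qquad∎$$

### 6.2 The Intermediate Terms

The constants in Theorem 1 do not depend on $f$, so $f$ may vary with $n$. Take $k=1$, $t=3$ and $f(u)=\cos(n^\alpha u)$, with $0<\alpha<\beta/D$. By Taylor's theorem, $E_m(f,a)\le(n^\alpha a)^m$, and this is the correct order for fixed $m$ as $n^\alpha a\to0$. Hence, with constants depending on $\alpha$,
$$R_{n,3}(f)\asymp\max_{m\ge1}n^{-m(\gamma_m-\alpha)}.$$
The sequence $m\gamma_m$ is strictly convex. Its increments are positive from $m=2$ onward and increase to $\beta/D$. So each $m\ge3$ is the unique maximizer for an interval of values of $\alpha$, and none of these terms can be dropped from $\Omega_{n,t}$.

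### 6.3 Application to Conditional Mutual Information

Let $(X,Y,Z)$ have a joint density in $\Sigma$, with $k=1$ and total dimension $d$. Its marginals satisfy the same bounds in lower dimensions. The Shannon conditional mutual information $I(X;Y\mid Z)$ is a signed sum of the entropies of $(X,Z)$, $(Y,Z)$, $Z$ and $(X,Y,Z)$. Corollary 2(b) and a union bound therefore give an estimator $\hat I$ satisfying (3). In particular, if $\beta\ge d/4$, then
$$\mathbb P\big(|\hat I-I(X;Y\mid Z)|>\varepsilon\big)\le Ce^{-cn\varepsilon^2}\qquad(0<\varepsilon\le1).$$
For every $\beta$ and every integer $t\in[3,n]$, the test that rejects conditional independence when $\hat I>C\rho_{n,t}$ has level at most $4e^{-t}$. Its power is at least $1-4e^{-t}$ whenever $I(X;Y\mid Z)>2C\rho_{n,t}$.
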